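\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\rk}{rk}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\NE}{\mathrm{NE}}

\begin{document}
\pagestyle{plain}
\title{The Cohen--Macaulay type of a Schubert variety depends on the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and the main result}

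We show that no combinatorial rule can give the Cohen--Macaulay type of
Schubert or Richardson varieties over all fields at once. The type depends on
the characteristic. Every prime is exceptional for some Schubert variety in
some $GL_n/B$, and the exceptional primes grow faster than any polynomial in $n$.

Let $\Bbbk$ be a field and $B\subset GL_n$ the group of upper triangular
matrices. Each $w\in S_n$ indexes a {\bf Schubert variety}
$X_w=\overline{BwB/B}$, whose $B$-orbits are represented by the points $vB$ with
$v\leq w$. This variety is normal and Cohen--Macaulay. Its
{\bf Cohen--Macaulay type} $CM_\Bbbk(v,w)$ at $vB$ is the minimal number of
generators of the canonical module of the local ring there. The type equals
$1$ exactly at the Gorenstein points.

Knutson, Woo and Yong \cite{KWY} showed that the local study of
{\bf Richardson varieties}, the intersections of Schubert varieties with
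opposite Schubert varieties, reduces to that of Schubert varieties. The type is
one of their examples: on a Richardson variety it is a product of two Schubert
types \cite[Corollary~3.2]{KWY}. What is left is to describe the numbers
$CM_\Bbbk(v,w)$, a question raised by Woo and Yong
\cite[Section~6]{WYII}, \cite[Section~7]{WYIII}.

The Gorenstein case suggests that the answer should depend only on $v$ and
$w$. Gorenstein Schubert varieties are characterized by patterns \cite{WYI};
for the Gorenstein locus see \cite{Perrin} and the recent preprint \cite{Dou}.
Certain other invariants are known to depend on $\Bbbk$. Hashimoto
\cite{Hashimoto} showed this for an intermediate Betti number of determinantal
rings, and Williamson \cite{Williamson} found very large torsion primes in the
intersection cohomology of Schubert varieties. We know of no earlier example
of this kind for the type, which is the last Betti number.

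All fields can be treated together. Let $\cX_w$ be the {\bf Schubert scheme},
the closure of the Schubert variety over $\QQ$ in the flag scheme over $\ZZ$.
It is flat over $\ZZ$, and its base change to any field is $X_w$
\cite[Chapter~II.14]{Jantzen}, \cite{Ramanathan}. Since the fibers are
Cohen--Macaulay, the relative dualizing sheaf $\omega_{\cX_w}$ commutes with base
change \cite[Theorem~3.6.1]{Conrad}. Define $M_{v,w}$ to be the pullback of
$\omega_{\cX_w}$ along the section $vB:\Spec\ZZ\to\cX_w$. This is a finitely
generated abelian group, and
\begin{equation}
\label{eqn:type}
CM_\Bbbk(v,w)=\dim_\Bbbk (M_{v,w}\otimes\Bbbk).
\end{equation}
So the type is independent of the field precisely when $M_{v,w}$ is torsion free.

\begin{Theorem}
\label{thm:main}
Every finitely generated abelian group is a direct summand of $M_{v,w}$ for
some $n$ and some $v\leq w$ in $S_n$. Moreover, there is an absolute constant
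$c$ such that, for every $m\geq 2$, the group $\ZZ/m$ occurs in this way with
$n\leq (2\log_2 m)^c$.
\end{Theorem}

Call a prime $p$ {\bf exceptional} for $(v,w)$ if
$CM_{\mathbb{F}_p}(v,w)>CM_{\QQ}(v,w)$.

\begin{Corollary}
\label{cor:primes}
Any finite set of primes is exceptional for a single pair $(v,w)$. There is an
$\epsilon>0$ such that, for all large $n$, some pair in $S_n$ has an exceptional
prime larger than $2^{n^\epsilon}$.
\end{Corollary}

This follows from (\ref{eqn:type}), Bertrand's postulate, and the fact that
$\cX_w$ is unchanged by the inclusion $S_n\subset S_{n+1}$. The gap between the
two types can be made as wide as one likes. Taking block sums of permutations
takes products of Schubert varieties, and the type is multiplicative on
products. Hence:

\begin{Corollary}
For each prime $p$, the ratio $CM_{\mathbb{F}_p}(v,w)/CM_\QQ(v,w)$ is unbounded.
\end{Corollary}

Let $\partial X_w$ be the union of the Schubert varieties properly contained in
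$X_w$. Its ideal sheaf in $X_w$ is locally isomorphic to the canonical sheaf
\cite{Ramanathan}. We obtain a statement purely about equations.

\begin{Corollary}
For each prime $p$ there are $v\leq w$ such that the ideal of $\partial X_w$ in
the local ring of $X_w$ at $vB$ needs more generators in characteristic $p$ than
in characteristic zero.
\end{Corollary}

Theorem~\ref{thm:main} is proved in Section~2. The groups $M_{v,w}$ turn out to
contain, as direct summands, all truncations of the coordinate rings of schemes
of commutative diagrams on a square grid. We then build prescribed torsion into
the nilpotents of those rings. Section~3 treats Richardson varieties and fibers
of resolutions, and says what remains open.

\section{Proof of Theorem~\ref{thm:main}}

Write $[t]=\{1,\ldots,t\}$ and order $\ZZ^2$ componentwise. Fix a function
$\delta:[t]^2\to\ZZ_{\geq 0}$. A {\bf grid diagram} of dimension $\delta$ over a
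commutative ring $R$ consists of the free modules $N(z)=R^{\delta_z}$, for
$z\in[t]^2$, and of linear maps $N(i,j)\to N(i+1,j)$ and $N(i,j)\to N(i,j+1)$
such that every unit square commutes. It thus has a well-defined map
$N(z)\to N(z')$ whenever $z\leq z'$.

Let $P_\delta$ be the polynomial ring over $\ZZ$ in the entries of these
matrices, and $I_\delta$ the ideal generated by the quadrics expressing that the
squares commute. The graded ring $C_\delta=P_\delta/I_\delta$ carries the
universal grid diagram. The theorem rests on two lemmas about these rings.

\begin{Lemma}
\label{lemma:summand}
Suppose that $\delta_z\leq D$ for all $z$, and let $d\geq 1$. Put
$n=(d+4D)(t+1)^2(t+2)/2$. Then there are $v\leq w$ in $S_n$ such that the
abelian group $(C_\delta)_{\leq d}$ is a direct summand of $M_{v,w}$.
\end{Lemma}

Given a set $\Gamma\subseteq[k]^2$ containing every pair $(i,i)$, define the
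graded ring
\[R_\Gamma=\ZZ[y_1,\ldots,y_k]\big/\big(y_1+\cdots+y_k,\ \ y_iy_j
\mbox{ for } (i,j)\in\Gamma\big).\]
Such quotients are familiar from work on the weak Lefschetz property of monomial
algebras, where their dependence on the characteristic is well known
\cite{MMN, Dao.Nair}.

\begin{Lemma}
\label{lemma:retract}
There are a function $\delta$ and ring homomorphisms
\[R_\Gamma\stackrel{\iota}{\longrightarrow}C_\delta
\stackrel{\rho}{\longrightarrow}R_\Gamma\]
such that $\rho\iota(y_i)=uy_i$ for all $i$, where $u\in 1+(y_1,\ldots,y_k)$.
The size $t$ of the grid, the numbers $\delta_z$ and the degrees of the elements
$\iota(y_i)$ are bounded by a fixed polynomial in $k$.
\end{Lemma}

The resolution in the next proof is of Bott--Samelson type; it is a form of the
resolution by bioriented flags in \cite{Cibotaru}. We choose its dimensions so
that it contracts no divisor and its canonical bundle is very positive on fibers.

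\medskip
\noindent
\emph{Proof of Lemma~\ref{lemma:summand}:}
Put $K=d+4D$. Assign to each standard basis vector $e_p$ of $E=\ZZ^n$ a position
$z(p)\in[t+1]^2$, so that position $(i,j)$ is used $Ki$ times and the second
coordinate of $z(p)$ weakly increases with $p$. Let $E_z$ be the span of the
$e_p$ with $z(p)\leq z$. The submodules $F_j=E_{(t+1,j)}$ are $B$-stable.

Extend $\delta$ by zero outside $[t]^2$. Put $r_z=\rk E_z-\delta_z$, with
$r_{ij}=0$ if $i=0$ or $j=0$, and
\[m_{ij}=r_{ij}-r_{i-1,j}-r_{i,j-1}+r_{i-1,j-1}\qquad (1\leq i,j\leq t+1).\]
Then $|m_{ij}-Ki|\leq 2D$. Therefore all $m_{ij}$ are positive, and
\begin{equation}
\label{eqn:theta}
\theta_{ij}:=m_{i+1,j+1}-m_{ij}\geq d\qquad (1\leq i,j\leq t).
\end{equation}

\noindent
\emph{Step 1: A resolution.} Let $Y$ be the scheme over $\ZZ$ of families of
subbundles $A_z\subseteq E$ of rank $r_z$, for $z\in[t+1]^2$, such that
$A_z\subseteq A_{z'}$ for $z\leq z'$ and $A_{t+1,j}=F_j$. We can choose the
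$A_{ij}$ one at a time, with $i$ decreasing and, for each $i$, with $j$
increasing. Each choice is subject only to
$A_{i,j-1}\subseteq A_{ij}\subseteq A_{i+1,j}$, where $A_{i0}=0$. The quotients
$A_{ij}/A_{i,j-1}$ and $A_{i+1,j}/A_{ij}$ have ranks
\[\sigma_{ij}=m_{1j}+\cdots+m_{ij}\mbox{ \ \ and \ \ }
\tau_{ij}=m_{i+1,1}+\cdots+m_{i+1,j}.\]
Thus $Y$ is a tower of Grassmann bundles, so it is integral, and smooth and
projective over $\ZZ$.

Let $\pi$ send a family to the partial flag $V_i=A_{i,t+1}$, $i\in[t]$, and let
$\cX$ be the image of $\pi$ with its reduced structure. It is integral, and its
generic fiber is closed and $B$-stable. So $\cX$ is a Schubert scheme in the
partial flag scheme.

Let $Y'\subseteq Y$ be the open set of points at which
$A_{i,j+1}\cap A_{i+1,j}=A_{ij}$ for all $(i,j)\in[t]^2$. One such equality
fails when the subspace $A_{i,j+1}/A_{ij}$, of corank $\tau_{i,j+1}$ in
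$A_{i+1,j+1}/A_{ij}$, meets the previously chosen subspace $A_{i+1,j}/A_{ij}$ of
rank $\tau_{ij}$. This has codimension
$\tau_{i,j+1}-\tau_{ij}+1=m_{i+1,j+1}+1\geq 2$.

By descending induction on $(i,j)$, the set $Y'$ is also the locus where
$A_{ij}=V_i\cap F_j$ for all $i,j$. It is therefore the preimage of the open set
of flags with $\dim V_i\cap F_j\leq r_{ij}$ for all $i,j$. On $Y'$, and after
any base change, $A_{ij}$ is the kernel of $V_i\to E/F_j$. So over that open set
$\pi$ is a proper monomorphism, that is, a closed immersion. It follows that
$\pi$ identifies $Y'$ with an open subscheme of $\cX$, and that the complement
of $Y'$ has codimension at least two in both $Y$ and $\cX$. The dualizing
sheaves of $Y$ and $\cX$ are Cohen--Macaulay with full support, so their
sections extend across these complements. Hence
\begin{equation}
\label{eqn:push}
\pi_*\omega_Y=\omega_\cX.
\end{equation}

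The choice of $A_{ij}$ contributes the factor
$\det(A_{ij}/A_{i,j-1})^{\tau_{ij}}\otimes\det(A_{i+1,j}/A_{ij})^{-\sigma_{ij}}$
to $\omega_Y$. For $(i,j)\in[t]^2$ the total exponent of $\det A_{ij}$ is
therefore
\[\tau_{ij}+\sigma_{ij}-\tau_{i,j+1}-\sigma_{i-1,j}=-\theta_{ij},\]
where $\sigma_{0j}=0$. The remaining factors are constant or are powers of the
$\det V_i$.

Let $\bar v$ be the coordinate flag $V_i=E_{(i,t+1)}$. Its standard affine
neighborhood is $\Spec S$, with $S$ a polynomial ring over $\ZZ$. Let $\fm$ be
the ideal of the variables. On this chart $V_i=gE_{(i,t+1)}$ for a unipotent
matrix $g\equiv 1 \pmod{\fm}$, so the $V_i$ are trivial bundles. On
$Y^\circ=\pi^{-1}(\Spec S)$ we get
\begin{equation}
\label{eqn:omega}
\omega_{Y^\circ}\cong\bigotimes_{z\in[t]^2}\det(E/A_z)^{\theta_z}.
\end{equation}

\noindent
\emph{Step 2: Grid diagrams in the fiber.} For each $z\in[t]^2$ choose a set
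$T_z$ of $\delta_z$ indices $p$ with $z(p)=z$, and use it to index the basis of
the module $N(z)$ of the universal diagram over $C=C_\delta$. Put $N(z)=0$ for
the other $z\in[t+1]^2$. Define a surjection $E_z\otimes C\to N(z)$ as follows.
If $p\in T_{z(p)}$, send $e_p$ to the image of the $p$-th basis vector under
$N(z(p))\to N(z)$. Send the other $e_p$ to zero.

These surjections are compatible with the maps of the diagram. Their kernels
are thus an increasing family of subbundles of ranks $r_z$, and they define a
morphism
\[\phi:\Spec C\longrightarrow\pi^{-1}(\bar v).\]
In particular $\bar v\in\cX$. Let $\cX_w$ be the preimage of $\cX$ in the
complete flag scheme and $vB$ a coordinate flag over $\bar v$. The map
$\cX_w\to\cX$ is smooth, so $\omega_{\cX_w}$ is the pullback of $\omega_\cX$
twisted by a line bundle. By (\ref{eqn:push}),
\[M_{v,w}\cong H^0(Y^\circ,\omega_Y)\big/\fm H^0(Y^\circ,\omega_Y).\]

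\noindent
\emph{Step 3: A splitting.} For $z\in[t]^2$, let
$T_z'=\{q: z(q)\not\leq z\}$. The wedge of the $e_q$, for $q\in T_z\cup T_z'$,
is a section $\Delta_z$ of $\det(E/A_z)$. Let $U\subseteq Y^\circ$ be the open
set where no $\Delta_z$ vanishes. It contains the image of $\phi$. There are
unique functions $b^z_{qp}$ on $U$ such that
\begin{equation}
\label{eqn:b}
e_p-\sum_{q\in T_z\cup T_z'}b^z_{qp}\,e_q\ \in\ A_z.
\end{equation}
By Cramer's rule, $\Delta_zb^z_{qp}$ extends to a section of $\det(E/A_z)$ on $Y$.

Using (\ref{eqn:omega}) and dividing by $\prod\Delta_z^{\theta_z}$, identify
$H^0(Y^\circ,\omega_Y)$ with an $S$-submodule $\Omega$ of $\cO(U)$. Let $L_e$ be
the $S$-span of the monomials of degree at most $e$ in the $b^z_{qp}$. By
(\ref{eqn:theta}) we have $L_d\subseteq\Omega$.

Suppose that $z(p)\leq z=(i,j)$ and $q\in T_z'$. We claim that
$b^z_{qp}\in\fm L_1$. Call the vector in (\ref{eqn:b}) $a$. Its coordinates lie
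in $L_1$, its $q$-th coordinate is $-b^z_{qp}$, and $a\in V_i\cap F_j$. If the
second coordinate of $z(q)$ exceeds $j$, then $a_q=0$. Otherwise the first
exceeds $i$, so $(g^{-1}a)_q=0$. As $g^{-1}\equiv 1\pmod{\fm}$, the claim follows.

For $z\leq z'$ in $[t]^2$, let $B_{z'z}$ be the matrix $(b^{z'}_{qp})$ with
$q\in T_{z'}$ and $p\in T_z$. If $z\leq z'\leq z''$, the inclusion
$A_{z'}\subseteq A_{z''}$ gives
\[b^{z''}_{q'p}=\sum_{q\in T_{z'}\cup T'_{z'}}b^{z''}_{q'q}\,b^{z'}_{qp}.\]
By the claim, the entries of $B_{z''z}-B_{z''z'}B_{z'z}$ lie in $\fm L_2$.

Let $\kappa:P_\delta\to\cO(U)$ be the ring homomorphism that sends the matrix of
each grid arrow $z\to z'$ to $B_{z'z}$. We have just shown that it sends the
quadrics generating $I_\delta$ into $\fm L_2$. Since these quadrics are
homogeneous, $\kappa$ sends $(I_\delta)_{\leq d}$ into $\fm L_d$. It therefore
induces a homomorphism of groups
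\[C_{\leq d}\longrightarrow\Omega/\fm\Omega\cong M_{v,w}.\]
On the other hand, $\phi^*:\cO(U)\to C$ kills $\fm$, and by construction it
sends $B_{z'z}$ to the matrix of $N(z)\to N(z')$. So the composite
$C_{\leq d}\to\Omega/\fm\Omega\to C$ is the inclusion. Following it by the
projection $C\to C_{\leq d}$ gives the desired splitting.\qed

\medskip
For Lemma~\ref{lemma:retract} we will write $R_\Gamma$ in terms of two flags in
special position. That position is recorded by the following planar
configuration. Its points are
\[o,\qquad a_i,\ b_i\quad(i\in[k]),\qquad
\lambda_e,\ \mu_e,\ \nu_e\quad(e\in\Gamma).\]
Let $s=1+2k+3|\Gamma|$ be their number. Let $\Lambda_i$ be the list of the
points $\lambda_{(i,j)}$ with given $i$, and $\Upsilon_j$ the list of the points
$\nu_{(i,j)}$ with given $j$, each in any order. Place the points in distinct
columns and distinct rows of an $s\times s$ array, in the following orders:
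\begin{align*}
\mbox{west to east:}\quad&
a_1,\ldots,a_k,\ \ o,\ \ \Lambda_1,b_1,\ldots,\Lambda_k,b_k,\ \
\mbox{the consecutive pairs }\mu_e,\nu_e;\\
\mbox{south to north:}\quad&
\mbox{the consecutive pairs }\lambda_e,\mu_e,\ \ o,\ \
a_k,\Upsilon_k,b_k,\ldots,a_1,\Upsilon_1,b_1.
\end{align*}
Let $\col\alpha$ and $\row\alpha$ be the places of $\alpha$ in these lists, and
write $\alpha<\beta$ if $\beta$ is strictly northeast of $\alpha$. Order the pairs
in the first list so that the $\nu_e$ are pairwise incomparable, and those in the
second so that the $\lambda_e$ are pairwise incomparable.

The following pairs $\alpha<\beta$ are called {\bf arrows}. Each has a label in
$[k]$:
\[o\xrightarrow{\,i\,}b_i,\quad a_i\xrightarrow{\,i\,}b_i\qquad(i\in[k]),\]
\[\lambda_e\xrightarrow{\,i\,}b_i,\quad
\lambda_e\xrightarrow{\,i\,}\mu_e,\quad
\mu_e\xrightarrow{\,j\,}\nu_e,\quad
a_j\xrightarrow{\,j\,}\nu_e\qquad(e=(i,j)\in\Gamma).\]
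The only two arrows that can be composed are $\lambda_e\to\mu_e\to\nu_e$.

A {\bf cell} is a pair $z=(i,j)\in[s-1]^2$. A point is west of $z$ if its column
is at most $i$ and east otherwise; it is south of $z$ if its row is at most $j$
and north otherwise. This defines sets of points $\SW_z$, $\NW_z$ and $\NE_z$.
The cell {\bf separates} a pair $\alpha<\beta$ if $\alpha\in\SW_z$ and
$\beta\in\NE_z$. A {\bf hole} is a cell that separates no arrow. Put
$z^+(\alpha)=(\col\alpha,\row\alpha)$ and $z^-(\alpha)=z^+(\alpha)-(1,1)$.

\begin{Lemma}
\label{lemma:holes}
\begin{enumerate}
\item[(i)] A cell $z^+(\alpha)$ separates only the arrows leaving $\alpha$, and a
cell $z^-(\alpha)$ separates only the arrows entering $\alpha$.
\item[(ii)] Every pair $\alpha<\beta$ that is not an arrow is separated by a hole.
\item[(iii)] The pair $\lambda_e<\nu_e$ is separated by a hole $z$ with
$\mu_e\in\NW_z$, and also by a hole $z$ with $\mu_e\notin\NW_z$.
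\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), it suffices to see that each arrow is a cover relation of $<$. The
columns between $o$ and $b_i$ hold points $\lambda_e$, which are south of $o$,
and points $b_{i'}$ with $i'<i$, which are north of $b_i$. The rows between
$a_i$ and $b_i$ hold points $\nu_e$, which are east of $b_i$. For
$\lambda_e\to b_i$, the intermediate columns hold only other $\lambda$'s. For
$a_j\to\nu_e$, the intermediate rows hold only other $\nu$'s. The remaining
arrows join adjacent rows or adjacent columns.

An arrow leaving $a_i$ is separated only by cells whose row is $\row a_i$ or
some $\row\nu_e$. An arrow $\lambda_e\to b_i$ is separated only by cells whose
column is some $\col\lambda_{e'}$. A cell separating $\lambda_e\to\mu_e$ has row
$\row\lambda_e$, and one separating $\mu_e\to\nu_e$ has column $\col\mu_e$.
Finally, a cell $(i,j)$ separating an arrow leaving $o$ has
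$\col o\leq i<\col b_k$ and $j\geq\row o$. Consequently each of
\begin{gather*}
(\col a_i,\row b_i),\qquad(\col b_k,\row o),\qquad(\col b_i,\row\mu_e),\\
(\col\nu_e,\row\mu_e),\qquad(\col\mu_e,\row\lambda_e)
\end{gather*}
is a hole, provided that it lies in $[s-1]^2$.

Now suppose that $\alpha<\beta$ is not an arrow. If $\alpha$ is some $b_i$ or
$\nu_e$, then $z^+(\alpha)$ is a hole by (i). In the other four cases, use the
first four holes above, in order:
\begin{itemize}
\item if $\alpha=a_i$, then $\beta$ is north of $b_i$;
\item if $\alpha=o$, then $\beta$ is east of $b_k$;
\item if $\alpha=\lambda_e\in\Lambda_i$, then $\beta$ is east of $b_i$ and north
of $\mu_e$;
\item if $\alpha=\mu_e$, then $\beta$ is east of $\nu_e$.
\end{itemize}
This proves (ii). For (iii), use the fifth hole and the third.
\end{proof}

\noindent
\emph{Proof of Lemma~\ref{lemma:retract}:} Write $R=R_\Gamma$.

\smallskip
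\noindent
\emph{Step 1: Two flags over $R$.} Put $x_{\beta\alpha}=y_i$ if $\alpha\to\beta$
is an arrow labeled $i$, and $x_{\beta\alpha}=0$ otherwise. By the monomial
relations of $R$,
\begin{equation}
\label{eqn:xx}
x_{\beta\gamma}x_{\gamma\alpha}=0\quad\mbox{for all }\alpha,\beta,\gamma.
\end{equation}
Let $E$ now be the free $R$-module with a basis $f_\alpha$ indexed by the points.
The vectors $g_\alpha=f_\alpha+\sum_\beta x_{\beta\alpha}f_\beta$ form a second
basis. Define
\[V_i=\langle g_\alpha:\col\alpha\leq i\rangle,\qquad
F_j=\langle f_\alpha:\row\alpha\leq j\rangle.\]

For a cell $z=(i,j)$ and points $\alpha\in\SW_z$, $\beta\in\NE_z$, put
\[\varphi_{z,\alpha}=g_\alpha-\sum_{\gamma\in\NW_z}x_{\gamma\alpha}g_\gamma,
\qquad
\psi_{z,\beta}=f_\beta^*-\sum_{\gamma\in\NW_z}x_{\beta\gamma}f_\gamma^*.\]
Then $\varphi_{z,\alpha}\in V_i$, and by (\ref{eqn:xx}),
\[\varphi_{z,\alpha}\equiv\sum_{\beta\in\NE_z}x_{\beta\alpha}f_\beta\pmod{F_j}.\]
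Dually, $\psi_{z,\beta}$ vanishes on $F_j$ and on the $g_\gamma$ with
$\gamma\in\NW_z$, while $\psi_{z,\beta}(g_\alpha)=x_{\beta\alpha}$.

We attach vectors and covectors to cells as follows.
\begin{itemize}
\item[(A)] To each hole $z$, attach the vectors $\varphi_{z,\alpha}$ for
$\alpha\in\SW_z$.
\item[(B)] If $\beta$ is some $b_i$ or $\nu_e$, attach to $z=z^-(\beta)$ the
vector $\varphi_{z,\alpha}-\varphi_{z,\alpha'}$ for each two arrows
$\alpha\to\beta$ and $\alpha'\to\beta$.
\item[(C)] If $\alpha$ is some $a_i$ or $\lambda_e$, attach to $z=z^+(\alpha)$ the
covector $\psi_{z,\beta}-\psi_{z,\beta'}$ for each two arrows
$\alpha\to\beta$ and $\alpha\to\beta'$.
\item[(D)] To $z=z^+(o)$, attach the covector $\sum_i\psi_{z,b_i}$.
\end{itemize}
In (B) and (C) the two arrows have the same label, and for (D) we have
$\sum y_i=0$. So Lemma~\ref{lemma:holes}(i) and the formulas above give:
\begin{equation}
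\label{eqn:attached}
\begin{array}{l}
\mbox{each vector attached to $(i,j)$ lies in $V_i\cap F_j$, and}\\
\mbox{each covector attached to $(i,j)$ vanishes on $V_i+F_j$.}
\end{array}
\end{equation}

\noindent
\emph{Step 2: The grid diagram.} We define a diagram $N$ over $R$ on the grid
$\{1-s,\ldots,s-1\}^2$, of size $t=2s-1$. For $1\leq i\leq s$ and
$0\leq i'\leq s-1$, put
\[N(i-s,i')=(V_i+V_{i'})/V_{i'},\qquad N(i',i-s)=(F_i+F_{i'})/F_{i'},\]
with the natural maps. This fills the axes and two of the quadrants, and
$N(0,0)=E$. We use the basis $f_\alpha$ at the origin, and the classes of the
appropriate $g_\alpha$, respectively $f_\alpha$, elsewhere.

For a cell $(i,j)$, let $N(i-s,j-s)$ be free on one symbol for each vector
attached to a cell $\leq(i,j)$. The maps among these modules are the inclusions.
Their maps to $N(i-s,0)=V_i$ and $N(0,j-s)=F_j$ send each symbol to its vector.
Dually, let $N(j,i)$ have one coordinate for each covector attached to a cell
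$\geq(i,j)$. The maps among these modules are the projections. The maps to them
from $N(0,i)=E/V_i$ and $N(j,0)=E/F_j$ evaluate the covectors. All of these maps
are defined, by (\ref{eqn:attached}), and every unit square commutes.

Let $\delta$ be the dimension of $N$; its values are $O(s^3)$. The diagram $N$
corresponds to a homomorphism $\rho:C=C_\delta\to R$.

\smallskip
\noindent
\emph{Step 3: Recovering the flags.} Let $\fa$ be the kernel of the composite
$C\to R\to R/(y_1,\ldots,y_k)=\ZZ$, and let $C'$ be the localization of $C$ at
$1+\fa$. The $y_i$ are nilpotent, so $\rho$ extends to $C'$. A square matrix
over $C'$ that is congruent to the identity modulo $\fa$ is invertible.

Let $\widetilde N$ be the universal diagram over $C'$, and put
$\widetilde E=\widetilde N(0,0)$. Let $\tilde f_\alpha\in\widetilde E$ be the
image of the basis element named $f_\alpha$ in $\widetilde N(0,\row\alpha-s)$.
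Let $\tilde g_\alpha$ be the image of the one named $g_\alpha$ in
$\widetilde N(\col\alpha-s,0)$. (For the easternmost point
$g_\alpha=f_\alpha$, so this makes sense at the origin too.) These are two bases
of $\widetilde E$, congruent modulo $\fa$, and they define flags
$\widetilde V_i$ and $\widetilde F_j$ as before.

The module $\widetilde N(i-s,0)$ has image $\widetilde V_i$ in $\widetilde E$,
because the images in it of the chosen elements $g_\alpha$ with
$\col\alpha\leq i$ are congruent to its basis modulo $\fa$. Likewise
$\widetilde N(0,j-s)$ has image $\widetilde F_j$.

Each attached vector or covector has a counterpart on $\widetilde E$: the image
of its symbol, or its coordinate of the map $\widetilde E\to\widetilde N(j,i)$.
Property (\ref{eqn:attached}) persists. For vectors, this is because
$\widetilde N(i-s,j-s)\to\widetilde E$ factors through both
$\widetilde N(i-s,0)$ and $\widetilde N(0,j-s)$. For covectors, the maps from
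these last two modules to $\widetilde N(j,i)$ factor through
$\widetilde N(i-s,i)=0$ and $\widetilde N(j,j-s)=0$, respectively.

We now change the two bases, without changing the flags, so that
\begin{equation}
\label{eqn:normal}
\tilde g_\alpha=\tilde f_\alpha+\sum_{\beta>\alpha}\xi_{\beta\alpha}\tilde f_\beta.
\end{equation}
This is the usual passage to a Kazhdan--Lusztig slice; compare
\cite[Lemma~A.4]{Kazhdan.Lusztig} and \cite[Section~3.2]{KWY}. Explicitly, the
transition matrix is congruent to the identity. So it factors as $\ell b'$, with
$\ell$ lower unitriangular and $b'$ upper triangular for the column order. Next
factor $\ell=b\ell'$, with $b$ upper and $\ell'$ lower unitriangular for the row
order. Both factors can be taken lower unitriangular for the column order, since
that group is the product of its root subgroups in any order. Absorb $b$ and
$b'$ into the bases. These factorizations are unique, and over $R$ the transition
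matrix already has the form (\ref{eqn:normal}). Hence $\rho$ sends $b$ and $b'$
to the identity, and $\rho(\xi_{\beta\alpha})=x_{\beta\alpha}$.

\smallskip
\noindent
\emph{Step 4: Recovering the relations.} Fix a cell $z=(i,j)$. The matrix of
$\widetilde V_i\to\widetilde E/\widetilde F_j$ has columns $\SW_z\cup\NW_z$ and
rows $\NE_z\cup\NW_z$. Its $\NW_z\times\NW_z$ block is unitriangular. The Schur
complement $H_z$ of this block has entries
\[(H_z)_{\beta\alpha}=\sum_{l\geq 0}\ \sum_{\substack{\alpha<\gamma_1<\cdots<\gamma_l<\beta\\
\gamma_1,\ldots,\gamma_l\in\NW_z}}(-1)^l\,
\xi_{\beta\gamma_l}\cdots\xi_{\gamma_1\alpha}
\qquad(\alpha\in\SW_z,\ \beta\in\NE_z),\]
where the term $l=0$ is $\xi_{\beta\alpha}$. By (\ref{eqn:attached}), a vector
$\sum c_\alpha\tilde g_\alpha$ attached to $z$ satisfies
$H_z\cdot(c_\alpha)_{\alpha\in\SW_z}=0$, and a covector
$\sum d_\beta\tilde f_\beta^*$ attached to $z$ satisfies
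$(d_\beta)_{\beta\in\NE_z}\cdot H_z=0$.

If $z$ is a hole, the columns $(c_\alpha)_{\alpha\in\SW_z}$ coming from (A) form
a matrix congruent to the identity. So $H_z=0$ for every hole.

\begin{Claim}
\label{claim:holes}
Regard the $\xi_{\beta\alpha}$ as indeterminates. The ideal of $\ZZ[\xi]$
generated by the entries of the $H_z$, for $z$ a hole, contains every product
$\xi_{\beta\gamma}\xi_{\gamma\alpha}$ and every $\xi_{\beta\alpha}$ for which
$\alpha<\beta$ is not an arrow.
\end{Claim}

\begin{proof}
Work modulo the ideal and use induction on $\col\beta-\col\alpha$. By induction,
the monomial of a chain from $\alpha$ to $\beta$ with at least two steps
vanishes unless each step is an arrow, that is, unless the chain is
$\lambda_e\to\mu_e\to\nu_e$. If $(\alpha,\beta)$ is not of the form
$(\lambda_e,\nu_e)$, all these monomials therefore vanish. If in addition it is
not an arrow, the hole from Lemma~\ref{lemma:holes}(ii) gives
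$\xi_{\beta\alpha}=0$. For $(\lambda_e,\nu_e)$, the two holes from
Lemma~\ref{lemma:holes}(iii) give
$\xi_{\nu_e\lambda_e}-\xi_{\nu_e\mu_e}\xi_{\mu_e\lambda_e}=0$ and
$\xi_{\nu_e\lambda_e}=0$.
\end{proof}

So in $C'$ we have $(H_z)_{\beta\alpha}=\xi_{\beta\alpha}$ for every cell $z$,
and this vanishes unless $\alpha\to\beta$ is an arrow.

Take $\beta$ as in (B) and fix an arrow $\alpha_0\to\beta$. Each other arrow
$\alpha'\to\beta$ gives a relation
$\sum_{\alpha\to\beta}c_\alpha\xi_{\beta\alpha}=0$, whose coefficients are
congruent modulo $\fa$ to those of $\xi_{\beta\alpha'}-\xi_{\beta\alpha_0}$.
Solving this square system shows that the variables of the arrows entering
$\beta$ are unit multiples of one another. By (C), the same holds for the arrows
leaving any $a_i$ or $\lambda_e$. Write $\sim$ for equality up to a unit. For
$e=(i,j)\in\Gamma$ we obtain
\[\xi_{\mu_e\lambda_e}\sim\xi_{b_i\lambda_e}\sim\xi_{b_io},\qquad
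\xi_{\nu_e\mu_e}\sim\xi_{\nu_ea_j}\sim\xi_{b_ja_j}\sim\xi_{b_jo}.\]
Claim~\ref{claim:holes} now gives $\xi_{b_io}\,\xi_{b_jo}=0$. Finally, (D) gives
$\sum_id_i\xi_{b_io}=0$ with $\rho(d_i)=1$.

Hence the elements $\eta_i=d_i\xi_{b_io}$ of $C'$ satisfy the defining relations
of $R$, and $\rho(\eta_i)=y_i$. These relations are homogeneous. So for a
suitable $h\in 1+\fa$, the $h\eta_i$ lift to elements of $C$ that satisfy the
relations in $C$. Define $\iota(y_i)$ to be these lifts, and $u=\rho(h)$.

\smallskip
\noindent
\emph{Step 5: The degree bound.} This step is needed only for the second
assertion of Theorem~\ref{thm:main}. Fix a lattice path for each composite map
used above. Then all the formulas of Steps 3 and 4 make sense in the localization
of $P=P_\delta$ at the preimage $\Sigma$ of $1+\fa$. We call the elements they
define \emph{quantities}. The equalities proved in $C'$ say that certain
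elements, which we call \emph{relations}, lie in the localization of $I_\delta$.

Say that a collection of quantities and relations has \emph{cost at most $D$} if
there is one $h\in\Sigma$ of degree at most $D$ such that $h$ times each quantity
lies in $P_{\leq D}$ and $h$ times each relation lies in $(I_\delta)_{\leq D}$.
The variables of $P$ and the quadrics generating $I_\delta$ have cost at most $2$.
Each of the following operations multiplies the cost by at most $s^{O(1)}$:
\begin{itemize}
\item adjoining any number of integer polynomials of degree $s^{O(1)}$ in the
quantities (replace $h$ by a power);
\item adjoining the inverses of $s^{O(1)}$ quantities congruent to $1$ (multiply
$h$ by their numerators);
\item adjoining any number of linear combinations of the relations, with
quantities as coefficients (replace $h$ by $h^2$).
\end{itemize}

Steps 3 and 4 use a bounded number of such operations, as we now check. The
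difference of the composites along two lattice paths is a combination of the
quadrics with coefficients of degree $O(s)$. The changes of basis, the two
triangular factorizations, the Schur complements and the linear systems from
(A), (B) and (C) form a bounded number of stages. Each stage uses polynomials of
degree $O(s)$ and inverts $O(s^2)$ determinants. The memberships in
Claim~\ref{claim:holes} are homogeneous for the grading
$\deg\xi_{\beta\alpha}=\col\beta-\col\alpha$, so they hold with coefficients of
degree less than $s$. The chains of unit multiples have at most three steps.

Thus the quantities $\eta_i$, together with the relations $\sum\eta_i$ and
$\eta_i\eta_j$ for $(i,j)\in\Gamma$, have cost $s^{O(1)}$. With the corresponding
$h$, the polynomials $h\eta_i$ have degree $s^{O(1)}$ and satisfy the relations
of $R$ modulo $I_\delta$. Since $s\leq 1+2k+3k^2$, the lemma is proved.\qed

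\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:main}:}
Let $A$ be a finitely generated abelian group. Choose a finite simplicial complex
of dimension at most two whose second integral cohomology group is $A$; a wedge
of spheres and Moore spaces will do. Let $\mathcal K$ be its barycentric
subdivision, with vertex set $[k]$. Let $\Gamma$ consist of the pairs $(i,j)$
such that $i=j$ or $\{i,j\}$ is not an edge of $\mathcal K$.

Three pairwise adjacent vertices of $\mathcal K$ span a triangle. So
$(R_\Gamma)_3$ is generated by the triangles of $\mathcal K$, with one relation
for each edge: the sum of the triangles containing it is zero. Color each vertex
by the dimension of the face that it subdivides, and orient the simplices by
increasing color. The coboundary of an edge missing the color $l$ is then
$(-1)^l$ times that same sum. Hence
\[(R_\Gamma)_3\cong H^2(\mathcal K;\ZZ)\cong A.\]

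Apply Lemma~\ref{lemma:retract}, and let $d\geq 1$ be at least three times the
degree of each $\iota(y_i)$. The composite
\[(R_\Gamma)_3\stackrel{\iota}{\longrightarrow}(C_\delta)_{\leq d}
\stackrel{\rho}{\longrightarrow}R_\Gamma\longrightarrow(R_\Gamma)_3\]
is the identity, because $u$ has constant term $1$. So $A$ is a direct summand of
$(C_\delta)_{\leq d}$. By Lemma~\ref{lemma:summand} it is a direct summand of some
$M_{v,w}$, with $n$ bounded by a fixed polynomial in $k$.

It remains to see that $k=O(\log m)$ is possible when $A=\ZZ/m$. Write
$m=\sum_{i=0}^l\epsilon_i2^i$ in binary and take the two-dimensional complex of
the presentation
\[\big\langle\, g_0,\ldots,g_l\ \big|\ g_i^2g_{i+1}^{-1}\ \ (0\leq i<l),\ \
g_0^{\epsilon_0}\cdots g_l^{\epsilon_l}\,\big\rangle.\]
Its boundary matrix is square with cokernel $\ZZ/m$, so its second cohomology is
$\ZZ/m$. The relators have total length $O(\log m)$, so it has a triangulation
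with $O(\log m)$ simplices.\qed

\section{Further consequences and comments}

\subsection{Richardson varieties and other Lie types}
Let $\Bbbk$ be algebraically closed, $B_-$ the opposite Borel subgroup, and $w_0$
the longest permutation. Consider a point of the Richardson variety
$X_w\cap\overline{B_-vB/B}$ that lies in $B\sigma B/B$ and in $B_-\tau B/B$. By
\cite[Theorem~1.1 and Corollary~3.2]{KWY} and (\ref{eqn:type}), the type at
this point is
\[\dim_\Bbbk\big(M_{\sigma,w}\otimes M_{w_0\tau,w_0v}\otimes\Bbbk\big).\]
Both groups have positive rank. The exceptional primes for the point are
therefore those of the two Schubert factors taken together; no cancellation
between the factors can occur.

If the Dynkin diagram of a reductive group contains $A_{n-1}$, then its Schubert
varieties include those of $GL_n/B$. So Corollary~\ref{cor:primes} holds for the
series $B$, $C$ and $D$ as well.

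\subsection{Fibers of resolutions}
Since every $\theta_z$ is positive, the bundle $\omega_Y$ in the proof of
Lemma~\ref{lemma:summand} is relatively ample. So $\pi$ is the relative canonical
model of $\cX$, and its fibers are intrinsic to the singularities.

\begin{Corollary}
For every prime $p$, some ring $C_\delta$ has $p$-torsion and is non-reduced
after tensoring with $\QQ$. For such a $\delta$, the fiber $\pi^{-1}(\bar v)$ is
not flat over $\ZZ$ and is non-reduced in characteristic zero.
\end{Corollary}

\begin{proof}
Choose $\Gamma$ with $(R_\Gamma)_3\cong\ZZ/p$. The map $\rho\iota$ of
Lemma~\ref{lemma:retract} is the identity on the associated graded ring of the
finite filtration by degree, so $\iota$ is injective. Also, $y_1$ is a nonzero
nilpotent of $R_\Gamma\otimes\QQ$. This gives the first assertion. For the second,
$\kappa$ induces a ring homomorphism
$C_\delta\to\cO(U\cap\pi^{-1}(\bar v))$ with left inverse $\phi^*$.
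\end{proof}

The use of nilpotents distinguishes our argument from universality theorems of
Mn\"ev type, such as those of \cite{Vakil}. Fibers of Bott--Samelson resolutions
are paved by affine spaces \cite{Gaussent}, so one does not expect to find
arbitrary varieties among their components. Accordingly, each linear relation in
Step~4 of the proof of Lemma~\ref{lemma:retract} holds only with coefficients
that we cannot control. The rings $R_\Gamma$ are usable because their relations
survive this: the units can be absorbed into the variables.

\begin{Example}
Let $k=3$ and $\Gamma=\{(1,1),(2,2),(3,3)\}$. Then
\[R_\Gamma\cong\ZZ[y_1,y_2]/(y_1^2,\ y_2^2,\ 2y_1y_2),\]
so $(R_\Gamma)_2\cong\ZZ/2$. Writing $i$ for $(i,i)$, the configuration has the
sixteen points
\begin{align*}
\mbox{west to east:}\quad&
a_1\,a_2\,a_3\ \ o\ \ \lambda_1\,b_1\ \lambda_2\,b_2\ \lambda_3\,b_3\ \
\mu_1\,\nu_1\ \mu_2\,\nu_2\ \mu_3\,\nu_3,\\
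\mbox{south to north:}\quad&
\lambda_3\,\mu_3\ \lambda_2\,\mu_2\ \lambda_1\,\mu_1\ \ o\ \
a_3\,\nu_3\,b_3\ a_2\,\nu_2\,b_2\ a_1\,\nu_1\,b_1.
\end{align*}
The variable $y_i$ is copied from $o\to b_i$ to both arrows of the path
$\lambda_i\to\mu_i\to\nu_i$. The holes on the two sides of that path force
$y_i^2=0$, and the covector at $o$ forces $y_1+y_2+y_3=0$.\qed
\end{Example}

\subsection{What remains open}
Theorem~\ref{thm:main} does not exclude a rule for the type in characteristic
zero alone. It does show that such a rule cannot come from a set of generators
of the canonical module that is minimal over every field. We have no control
over the complement of our summand in $M_{v,w}$, so we do not know which finite
sets occur as the exact set of exceptional primes. Finally, the permutations
that we construct are very large, and we do not know the least $n$ for which
the type depends on the field.

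\end{document}
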